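\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem*{ques*}{Question}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{ex}[theo]{Example}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\hull}{\operatorname{hull}}
\newcommand{\id}{\operatorname{id}}

\title[Mapping degrees of cubulated manifolds]{Euler characteristic, simplicial volume and mapping degrees of cubulated manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
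A closed oriented manifold is \emph{strongly inflexible} if the maps to it from any fixed manifold have bounded degree. The classical sufficient condition is positive simplicial volume. Gromov asked whether every closed aspherical manifold of non-zero Euler characteristic satisfies this condition. We prove that it does, in every dimension, whenever the fundamental group acts properly and cocompactly on a CAT(0) cube complex. The group need not be hyperbolic, virtually special or residually finite.

For non-positively curved cubical manifolds we bound the Euler characteristic linearly by the simplicial volume, with a constant depending only on the maximal number of edges at a vertex. In particular, this settles Gromov's question for the Davis manifolds of all flag spheres. Both results follow from a boundedness theorem for cohomology classes supported near the diagonal of a cube complex.
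\end{abstract}

\maketitle

\section*{Introduction}

Let $N$ and $M$ be closed connected oriented $n$-manifolds. The degree of a map $f\colon N\to M$ is the integer with $f_*[N]=\deg f\cdot[M]$. Following Crowley and L\"oh \cite{CL15}, one calls $M$
\begin{itemize}
\item \emph{inflexible} if its self-maps have only the degrees $-1$, $0$ or $1$, and
\item \emph{strongly inflexible} if, for each $N$, only finitely many integers occur as degrees of maps $N\to M$.
\end{itemize}
Bounds on degrees are expressed by functorial semi-norms on homology. The prototype is the $\ell^1$-semi-norm, whose value on the fundamental class is the \emph{simplicial volume}
\[
\|M\|=\inf\Big\{\sum|a_i| \;\Big|\; \sum a_i\sigma_i \text{ is a real fundamental cycle of } M\Big\}
\]
of Gromov \cite{Gro82}. Since $|\deg f|\cdot\|M\|\leq\|N\|$, a manifold of positive simplicial volume is strongly inflexible.

Inflexibility is expected to be typical in large dimensions, see \cite{Ama11}, \cite{CL15}. One would therefore like to recognise it from an invariant that is easy to compute. Among simply-connected manifolds the Euler characteristic is of no use for this: the flexible manifolds studied by Amann \cite{Ama11} include the homogeneous spaces of positive Euler characteristic. For aspherical manifolds the opposite is predicted.

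\begin{ques*}[{Gromov, \cite[p.~232]{Gro93}}]
Let $M$ be a closed oriented aspherical manifold. Does $\|M\|=0$ imply $\chi(M)=0$?
\end{ques*}

We refer to \cite{LMR22} for a survey. The answer is positive in dimensions at most three. Most other known cases arise because one of the two invariants can be determined separately. The Euler characteristic vanishes if the fundamental group is infinite and amenable \cite{CG86}. The simplicial volume is positive, in dimensions at least two, if the fundamental group is hyperbolic \cite{Min01} or if $M$ is locally symmetric of non-compact type \cite{LS06}, \cite{Buc07}. For non-positively curved Riemannian manifolds of dimension four the question was answered by Kim and Wan \cite{KW25} by means of the Gauss--Bonnet formula.

Cube complexes are one of the principal sources of aspherical manifolds, through right-angled reflection groups and hyperbolisation \cite{Dav08}. The resulting manifolds may contain many flats, and both vanishing and positive simplicial volume occur among them. Milizia \cite{Mil24} studied Gromov's question for the Davis manifolds associated with flag spheres. He obtained partial results in dimension four, and to our knowledge the question has remained open even for these.

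We call a group \emph{cubulated} if it acts properly and cocompactly by automorphisms on a CAT(0) cube complex. The complex need not be a manifold, and its dimension is arbitrary.

\begin{main}\label{theoA}
Let $M$ be a closed connected oriented aspherical manifold with cubulated fundamental group. If $\chi(M)\neq0$, then $\|M\|>0$. In particular, $M$ is then strongly inflexible.
\end{main}

A \emph{non-positively curved cubical manifold} is a manifold with the structure of a locally CAT(0) cube complex. For these we obtain an inequality of Milnor--Wood type.

\begin{main}\label{theoB}
For every $d$ there is a constant $K(d)$ such that
\[
|\chi(M)|\leq K(d)\cdot\|M\|
\]
for every closed connected oriented non-positively curved cubical manifold $M$ with at most $d$ edges at each vertex.
\end{main}

The Euler class is the restriction to the diagonal of a class on $M\times M$ that is supported near the diagonal. Our main result says that on a cube complex all classes of this kind are bounded. If a group $\Gamma$ acts freely on a CAT(0) cube complex $X$, then the cubical chains of $X\times X$, with the diagonal action, form a free resolution of $\rr$. Hence an invariant cubical $n$-cocycle $U$ on $X\times X$ defines a class $[U]\in H^n(\Gamma;\rr)$.

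\begin{main}\label{theoC}
For all $d,\rho,n\geq1$ there is a constant $K(d,\rho,n)$ with the following property. Let $\Gamma$ act freely on a CAT(0) cube complex $X$ with at most $d$ edges at each vertex. Let $U$ be a bounded $\Gamma$-invariant cubical $n$-cocycle on $X\times X$ such that $U(c\times c')=0$ whenever the cubes $c$ and $c'$ have combinatorial distance at least $\rho$. Then $[U]\in H^n(\Gamma;\rr)$ is represented by a group cocycle of supremum norm at most $K(d,\rho,n)\cdot\|U\|_\infty$.
\end{main}

Let us indicate the idea. We must push the diagonal image of a large simplex away from the diagonal, except at boundedly many places. In a tree, most points of the convex hull of a finite set lie on long segments. There one can move two copies of the point apart along the segment. There are two ways to do so, and one takes their average. In a cube complex we replace segments by certain local product factors of the hull, which we call \emph{strands}. Ramsey's theorem shows that strands exist at all but boundedly many places. At a place with $k$ strands, the ways of moving apart form a sphere $\s^{k-1}$. Strands may split, and new ones may appear, when we pass to a face. We show that the averages can nevertheless be chosen compatibly, because every such change increases $k$.

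Two ingredients have well-known predecessors. Averaging over signs is the device in the Sullivan--Smillie bound for the Euler class of a flat bundle, see \cite{Sul76}, \cite[1.3]{Gro82}. Bounding a cocycle by confining its non-zero contributions to boundedly many places goes back to Brooks \cite{Bro81}. In cube complexes this principle underlies the median class \cite{CFI16} and median quasimorphisms \cite{BFL24}.

\medskip

\textbf{Chains and cohomology have real coefficients. All chain maps between augmented complexes are required to preserve the augmentation.}

\medskip

\noindent\textbf{Structure of the article.} In section \ref{sec01} we straighten simplices to cubical chains with bounded coefficients. In section \ref{sec02} we introduce strands and show that they exist at almost all places. In section \ref{sec03} we use them to move the diagonal, which proves theorem \ref{theoC}. Theorems \ref{theoA} and \ref{theoB} and the application to Davis manifolds are derived in section \ref{sec04}.

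\section{Straightening with bounded coefficients}\label{sec01}

In sections \ref{sec01}--\ref{sec03} we fix $X$, $\Gamma$, $d$ and $\rho$ as in theorem \ref{theoC}. Note that $\dim X\leq d$. Since finite groups acting on $X$ have fixed points, $\Gamma$ is torsion-free. It therefore acts freely on the cubes and on the non-empty finite sets of vertices. We orient the cubes invariantly. A quantity is called \emph{uniformly bounded} if it has a bound depending only on $d$, on $\rho$ and on the degree under consideration.

We recall the standard facts on CAT(0) cube complexes that we need, see \cite{Rol98}, \cite{Sag14}. Distances are measured in the $1$-skeleton. A hyperplane divides the vertices into two classes. They span two convex subcomplexes, the complementary \emph{halfspaces} $h$ and $\bar h$. The hyperplane \emph{cuts} a subcomplex, or a set of vertices, if this meets both $h$ and $\bar h$. Two hyperplanes \emph{cross} if all four intersections of their halfspaces are non-empty. Two halfspaces are \emph{nested} if one contains the other.
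\begin{enumerate}
\item[(F1)] Non-empty convex subcomplexes are contractible. Finitely many convex subcomplexes that meet pairwise have a common vertex (Helly property).
\item[(F2)] At most $d$ hyperplanes cross pairwise. If the hyperplanes of $h$ and $k$ are distinct and do not cross, then exactly one of $k$ and $\bar k$ is nested with $h$.
\item[(F3)] The distance between two convex subcomplexes is the number of hyperplanes separating them. If a vertex $x$ lies outside a convex subcomplex $N$, then some hyperplane dual to an edge at $x$ separates $x$ from $N$.
\item[(F4)] Every vertex $x$ has a unique nearest vertex $r_N(x)$ in a convex subcomplex $N$. No hyperplane cutting $N$ separates $x$ from $r_N(x)$. If $N'\subseteq N$, then $r_{N'}r_N=r_{N'}$.
\item[(F5)] The convex hull $\hull(\sigma)$ of a finite set of vertices is a finite complex. It is cut by exactly the hyperplanes that cut $\sigma$.
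\end{enumerate}
A convex subcomplex cut by $m$ hyperplanes has at most $2^m$ vertices. So the size of $\hull(\sigma)$ is bounded in terms of the cardinality and the diameter of $\sigma$.

We use acyclic carriers with control of norms. By a \emph{based complex} we mean an augmented chain complex $A_*$ with a basis that is freely permuted by $\Gamma$, subject to two conditions. Basis elements of degree $0$ have augmentation $1$. The boundary of a basis element of degree $k$ is a signed sum of at most $k+2$ basis elements, its \emph{faces}.

\begin{lemma}\label{lemma01}
Let $Z$ be $X$ or $X\times X$. Assign equivariantly to each basis element $a$ of a based complex $A_*$ a finite contractible subcomplex $L(a)\subseteq Z$, such that $L(a')\subseteq L(a)$ for all faces $a'$ of $a$. Then there is an equivariant chain map $f\colon A_*\to C_*(Z)$ such that $f(a)$ is supported in $L(a)$, and $\|f(a)\|_1$ is bounded in terms of the degree of $a$ and the number of cubes of $L(a)$. A map with these properties on a based subcomplex can be extended to such a map on $A_*$.
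\end{lemma}
\begin{proof}
Proceed by induction on the degree, one orbit at a time. In degree $0$ choose a vertex of $L(a)$. In positive degree, $f(\partial a)$ is a reduced cycle in $L(a)$. Let $f(a)$ be a filling of least $\ell^1$-norm. There are only finitely many cube complexes with a given number of cubes, so the ratio between the norm of the filling and that of the cycle is bounded in terms of this number.
\end{proof}

Let $E_*$ be the based complex spanned by all tuples $\alpha=(x_0,\dots,x_k)$ of vertices of $X$, with the usual boundary. It is a free resolution of $\rr$. We write $\hull(\alpha)$ for the hull of the set of entries.

\begin{prop}\label{prop01}
There is an equivariant chain map $s\colon E_*\to C_*(X)$ such that $s(\alpha)$ is supported in $\hull(\alpha)$ and has uniformly bounded coefficients.
\end{prop}
\begin{proof}
Call an equivariant chain map $s$ \emph{admissible} if $s(\alpha)$ is supported in $\hull(\alpha)$ and its coefficients are bounded in terms of $d$, the degree and the diameter of $\alpha$. Lemma \ref{lemma01} provides such a map. Write $s_c(\alpha)$ for the coefficient of the cube $c$ in $s(\alpha)$.

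For a cube $c$, let $N_c$ be the convex hull of all cubes containing $c$ and of all edges meeting one of these cubes. Its size is uniformly bounded. Put $r_c=r_{N_c}$. For $c\subseteq c'$ we have $N_{c'}\subseteq N_c$, and hence $r_{c'}r_c=r_{c'}$.

By (F3), the cube $c$ fails to lie in $\hull(\alpha)$ exactly when some vertex $x$ of $c$ is separated from $\alpha$ by a hyperplane dual to an edge at $x$. These hyperplanes cut $N_c$. So (F4) gives:
\begin{equation}\label{eqn01}
\text{whether $c\subseteq\hull(\alpha)$ depends only on the set of entries of $r_c\alpha$.}
\end{equation}

Call $s_c$ \emph{local} if $s_c(\alpha)=s_c(r_c\alpha)$ for all $\alpha$. The diameter of $r_c\alpha$ is uniformly bounded, and $s(x)=x$ in degree $0$. It therefore suffices to find an admissible map for which $s_c$ is local whenever $\dim c\geq1$. We do this by downward induction on $k=\dim c$, in at most $d$ steps.

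Suppose that $s_{c'}$ is local for $\dim c'>k$. For each $k$-cube $c$ consider the prism operator
\[
T_c(x_0,\dots,x_j)=\sum_i(-1)^i(x_0,\dots,x_i,r_cx_i,\dots,r_cx_j).
\]
It satisfies $\partial T_c+T_c\partial=r_c-\id$. Define $\eta\colon E_{k-1}\to C_k(X)$ by
\[
\eta(\alpha)=\sum_{\dim c=k}s_c(T_c\alpha)\,c,
\]
and put $\eta=0$ in the other degrees. By \eqref{eqn01}, only cubes $c\subseteq\hull(\alpha)$ contribute. For these cubes the tuples occurring in $T_c\alpha$ have diameter bounded in terms of $d$ and the diameter of $\alpha$. Hence $s'=s+\partial\eta+\eta\partial$ is admissible. It agrees with $s$ in degrees above $k$, and for a $k$-cube $c$ we have
\[
s'_c=s_c+s_cT_c\partial=s_cr_c-s_c\partial T_c.
\]
The first term on the right depends only on $r_c\alpha$. Since $s$ is a chain map, $s_c\partial$ is a signed sum of the functions $s_{c'}$ over the $(k+1)$-cubes $c'\supseteq c$. These are local, and $r_{c'}=r_{c'}r_c$. So the second term also depends only on $r_c\alpha$, and $s'_c$ is local.
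\end{proof}

We shall need to remember, along with each cube, the face of the simplex that it comes from. Let $\QQ$ be the poset of cubes of $X$, and let $\FF$ be the poset of non-empty finite sets of vertices. Both are ordered by inclusion. Put
\[
P=\{(c,\sigma)\in\QQ\times\FF\mid c\subseteq\hull(\sigma)\},
\]
with the product order. For a poset, $C_*$ denotes the simplicial chains of the order complex. Thus $C_*(P)$ is a based complex, with basis the simplices $p_0<\dots<p_k$.

\begin{cor}\label{cor01}
There is an equivariant chain map $\lambda\colon E_*\to C_*(P)$ such that $\lambda(\alpha)$ has uniformly bounded coefficients and involves only pairs $(c,\sigma)$ in which $\sigma$ consists of entries of $\alpha$.
\end{cor}
\begin{proof}
Choose equivariantly a vertex $v(\sigma)\in\sigma$ for each $\sigma\in\FF$. Let $b\colon C_*(X)\to C_*(\QQ)$ be barycentric subdivision. Combining the Alexander--Whitney diagonal with the shuffle product $\times$, we obtain a chain map $C_*(\FF)\to C_*(\QQ\times\FF)$,
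\[
(\sigma_0<\dots<\sigma_k)\longmapsto\sum_{i=0}^k b\,s\big(v(\sigma_0),\dots,v(\sigma_i)\big)\times(\sigma_i<\dots<\sigma_k).
\]
The cubes in the $i$-th summand lie in $\hull(\sigma_i)$, so the image lies in $C_*(P)$. Up to sign, the coefficients of each summand are coefficients of $s$. Now precompose with the barycentric subdivision $E_*\to C_*(\FF)$. It sends a tuple of degree $k$ to a signed sum of at most $(k+1)!$ flags of subsets of its entries.
\end{proof}

\section{Strands in convex hulls}\label{sec02}

Let $c$ be a cube and $h$ a halfspace containing it. The \emph{depth of $h$ over $c$} is the largest $m$ for which there are halfspaces
\[
c\subseteq h_1\subsetneq h_2\subsetneq\dots\subsetneq h_m=h.
\]
We assign the same depth to the hyperplane of $h$, and depth $0$ to the hyperplanes cutting $c$. We record two observations.
\begin{enumerate}
\item[(D1)] At most $d$ hyperplanes of any given depth separate $c$ from a given vertex.
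\item[(D2)] If $h$ has depth at least $\rho$, then there are halfspaces $c\subseteq h_1\subsetneq\dots\subsetneq h_\rho\subseteq h$ such that $h_i$ has depth $i$.
\end{enumerate}
For (D1), two such hyperplanes that did not cross would have nested halfspaces containing $c$, and thus different depths. For (D2), take the beginning of a chain of maximal length.

For $p=(c,\sigma)\in P$, let $B_p$ be the intersection of $\hull(\sigma)$ with all halfspaces that contain $c$ and have depth greater than $\rho$ over $c$. This is a convex subcomplex containing $c$. Let $\HH_p$ be the set of hyperplanes cutting $B_p$.

\begin{lemma}\label{lemma02}
The sizes of $B_p$ and $\HH_p$ are uniformly bounded. If $p\leq q$, then $B_p\subseteq B_q$ and $\HH_p\subseteq\HH_q$. A hyperplane belongs to $\HH_{(c,\sigma)}$ if and only if it cuts $\sigma$ and has depth at most $\rho$ over $c$.
\end{lemma}
\begin{proof}
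By (D1), the vertices of $B_p$ have distance at most $\rho d$ from $c$. This gives the first assertion. The second holds because depth can only increase when a cube is replaced by a face.

In the third assertion the condition is clearly necessary, and it is sufficient in depth $0$. So let $h\supseteq c$ have depth at most $\rho$, and suppose that $\bar h$ meets $\sigma$. Then $\bar h$ meets every halfspace $k\supseteq c$ of depth greater than $\rho$, since otherwise $k\subseteq h$. Only finitely many such $k$ are needed to cut out $B_p$ from $\hull(\sigma)$. By the Helly property, $\bar h$ meets $B_p$.
\end{proof}

Turn $\HH_p$ into a graph by joining two hyperplanes if they do \emph{not} cross. Hyperplanes in different components cross, so there are at most $d$ components. They correspond to the irreducible product factors of $B_p$.

\begin{defi}\label{defi01}
Let $p=(c,\sigma)\in P$. A \emph{strand} at $p$ is a set $a$ of halfspaces, consisting of one halfspace for each hyperplane in some component of $\HH_p$, with the following properties.
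\begin{enumerate}
\item[(S1)] Any two halfspaces in $a$ whose hyperplanes do not cross are nested.
\item[(S2)] The set $a$ has at least $\rho$ elements.
\item[(S3)] If $\emptyset\neq\tau\subseteq\sigma$ and $\hull(\tau)$ meets $c$, then every hyperplane of $a$ cuts $\tau$.
\end{enumerate}
Let $I_p$ be the set of strands at $p$. We call $p$ \emph{regular} if $I_p\neq\emptyset$, and \emph{singular} otherwise.
\end{defi}

Condition (S1) directs the factor from one end to the other, and (S2) says that the ends are far apart. Condition (S3) ensures that the factor persists in every face of $\sigma$ whose hull passes through $c$.

Taking complements turns a strand $a$ into a strand $-a$. By (F2) and connectedness, a strand is determined by any one of its halfspaces. Hence each component of $\HH_p$ carries either no strand or exactly two. In particular, distinct strands at $p$ are disjoint sets of halfspaces, and $|I_p|\leq2d$.

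\begin{ex}
Let $X$ be the squared plane, and let $\sigma$ consist of two opposite corners of a large rectangle. At a cube of the rectangle that is far from both points of $\sigma$ there are four strands: two horizontal and two vertical ones. This remains true at the other two corners. The two points of $\sigma$ are singular by (S3).
\end{ex}

A \emph{signed set} is a non-empty finite set with a fixed-point-free involution $a\mapsto-a$. A \emph{morphism} $\varphi\colon I'\to I$ of signed sets assigns to the elements $b\in I'$ pairwise disjoint non-empty subsets $\varphi(b)\subseteq I$, such that $\varphi(-b)=-\varphi(b)$. Morphisms are composed by taking unions. If a morphism $I'\to I$ exists, then $|I'|\leq|I|$. In case of equality the morphism is an isomorphism.

\begin{lemma}\label{lemma03}
Let $p\leq q$ with $q$ regular. Then $p$ is regular, and
\[
\varphi_{pq}(b)=\{a\in I_p\mid a\subseteq b\}
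\]
defines a morphism $I_q\to I_p$. Moreover, $\varphi_{pq}\varphi_{qr}=\varphi_{pr}$ whenever $p\leq q\leq r$ and $r$ is regular.
\end{lemma}
\begin{proof}
Write $p=(c,\sigma)$. Let $b\in I_q$, and let $A$ be its component of $\HH_q$. Then $A\cap\HH_p$ is a union of components of $\HH_p$. With the halfspaces chosen by $b$, each of them inherits (S1) and (S3). We show that one of them has at least $\rho$ elements.

Condition (S3) at $q$, applied to $\tau=\sigma$, shows that all hyperplanes of $A$ cut $\sigma$. If they all have depth at most $\rho$ over $c$, then $A$ is itself a component of $\HH_p$, and we are done.

Otherwise, some hyperplane of $A$ bounds a halfspace $h\supseteq c$ of depth greater than $\rho$. Choose $h_1,\dots,h_\rho$ as in (D2). The hull of $\sigma$ contains $c$ and meets $\bar h$, so it is cut by the hyperplane of each $h_i$. By lemma \ref{lemma02}, these $\rho$ hyperplanes lie in $\HH_p\subseteq\HH_q$. They do not cross the hyperplane of $h$, so they lie in $A$. They do not cross each other, so they lie in a single component of $\HH_p$.

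Thus $\varphi_{pq}(b)\neq\emptyset$. The other properties of a morphism are clear.

For the last assertion, let $a\in I_p$ be contained in $e\in I_r$. The component of $\HH_q$ containing the hyperplanes of $a$ is contained in the component of $e$. With the halfspaces chosen by $e$ it satisfies (S1) and (S3). It satisfies (S2) because it contains $a$. So there is $b\in I_q$ with $a\subseteq b\subseteq e$. This proves $\varphi_{pr}(e)\subseteq\varphi_{pq}\varphi_{qr}(e)$, and the reverse inclusion is obvious.
\end{proof}

The next proposition is the geometric core of the argument. Its bound does not depend on the diameter of $\sigma$.

\begin{prop}\label{prop02}
Let $\sigma$ have at most $n+1$ elements. Then the number of cubes $c\subseteq\hull(\sigma)$ for which $(c,\sigma)$ is singular is bounded in terms of $d$, $\rho$ and $n$.
\end{prop}
\begin{proof}
Choose $m\geq d$, depending only on $d$ and $\rho$, such that $|\HH_p|\leq m$ for all $p$. We show that every sufficiently long sequence of distinct cubes $c_i\subseteq\hull(\sigma)$ contains a cube for which $p_i=(c_i,\sigma)$ is regular. Abbreviate $B_i=B_{p_i}$ and $\HH_i=\HH_{p_i}$.

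\medskip

We first pass to a homogeneous subsequence. Balls of a given radius have bounded size, so we may assume that the $c_i$ have pairwise distance greater than $\rho d$. Enumerate the hyperplanes of $\HH_i$ and choose a halfspace for each. This gives halfspaces $h_i^\nu$ for $1\leq\nu\leq|\HH_i|$. By the pigeonhole principle we may assume that the following data do not depend on $i$:
\begin{itemize}
\item the number $|\HH_i|$;
\item for each $\nu$, the set $h_i^\nu\cap\sigma$;
\item for each $\nu$, whether or not $c_i\subseteq h_i^\nu$.
\end{itemize}
The set $h_i^\nu\cap\sigma$ is a non-empty proper subset of $\sigma$. Hence $h_i^\nu$ meets $h_j^\nu$, and their complements meet as well. For $i<j$ this leaves four possibilities: the two halfspaces are equal, their hyperplanes cross, $h_i^\nu\subsetneq h_j^\nu$, or $h_i^\nu\supsetneq h_j^\nu$.

By Ramsey's theorem there is a subsequence, indexed by $-m\leq i\leq m$, on which the possibility that occurs depends only on $\nu$. The length of the original sequence needed for all these steps depends only on $d$, $\rho$ and $n$. Crossing is excluded by (F2). We call $\nu$ \emph{fixed} in the case of equality, and \emph{moving} otherwise. Passing to complements where necessary, we have for each moving $\nu$
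\[
h_{-m}^\nu\subsetneq\dots\subsetneq h_0^\nu\subsetneq\dots\subsetneq h_m^\nu.
\]

Let $\nu$ be moving and $|i-j|\geq m$. The complex $B_j$ is cut by the hyperplane of $h_j^\nu$. If it were also cut by that of $h_i^\nu$, it would be cut by all the intermediate ones, hence by more than $m$ hyperplanes. So $B_j$ lies on one side of the hyperplane of $h_i^\nu$, and the nesting determines the side. In particular,
\begin{align}
\label{eqn02} B_{-m}&\subseteq h_0^\nu, & B_m&\subseteq\bar h_0^\nu,\\
\label{eqn03} B_0&\subseteq h_m^\nu, & B_0&\subseteq\bar h_{-m}^\nu.
\end{align}

\medskip

We now find a strand at $p_0$. A fixed hyperplane cuts both $B_{-m}$ and $B_m$. By \eqref{eqn02}, it crosses every moving hyperplane of $\HH_0$. Therefore the moving hyperplanes form a union of components of $\HH_0$. We equip these components with the halfspaces $h_0^\nu$.

By \eqref{eqn02}, any two of these halfspaces meet, and so do their complements. If their hyperplanes do not cross, they must be nested. This is (S1).

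Suppose that $\emptyset\neq\tau\subseteq\sigma$ is not cut by the hyperplane of $h_0^\nu$, where $\nu$ is moving. All the $h_i^\nu$ have the same intersection with $\sigma$. So either $\tau\subseteq h_{-m}^\nu$ or $\tau\subseteq\bar h_m^\nu$. In both cases \eqref{eqn03} shows that $\hull(\tau)$ misses $B_0$, which contains $c_0$. This is (S3).

Finally, more than $\rho d$ hyperplanes separate $c_0$ from $c_m$. By (D1), one of them has depth greater than $\rho$ over $c_0$. Then (D2) yields $\rho$ pairwise non-crossing hyperplanes of depths $1,\dots,\rho$ that separate $c_0$ from $c_m$. They cut $\hull(\sigma)$, so they belong to $\HH_0$. None of them is fixed, because for a fixed $\nu$ we have $c_0\subseteq h_0^\nu$ if and only if $c_m\subseteq h_0^\nu$. They therefore lie in a single moving component, and this component satisfies (S2). Hence $p_0$ is regular.
\end{proof}

\section{Moving the diagonal}\label{sec03}

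For a signed set $I$, let $\Sigma(I)$ be the poset of non-empty subsets $\varepsilon\subseteq I$ with $\varepsilon\cap(-\varepsilon)=\emptyset$. This is the face poset of the boundary of a cross-polytope. Its order complex is a sphere of dimension $|I|/2-1$. A morphism $\varphi\colon I'\to I$ induces a strictly order-preserving map $\Sigma(I')\to\Sigma(I)$ by taking unions. We denote this map, and the induced chain map, by $\varphi$ again.

The next lemma chooses an ``average point'' in each of these spheres, compatibly with all morphisms up to coherent homotopy.

\begin{lemma}\label{lemma04}
One can assign to every sequence of morphisms
\[
I_0\xleftarrow{\ \varphi\ }I_1\longleftarrow\dots\longleftarrow I_k
\]
a chain $\theta(I_0,\dots,I_k)\in C_k(\Sigma(I_0))$, compatibly with isomorphisms of sequences, such that $\theta(I_0)$ has augmentation $1$ and, for $k\geq1$,
\begin{equation}\label{eqn04}
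\partial\theta(I_0,\dots,I_k)=\varphi\,\theta(I_1,\dots,I_k)+\sum_{j=1}^k(-1)^j\theta(I_0,\dots,\widehat{I_j},\dots,I_k).
\end{equation}
Here the adjacent arrows are composed when a term is omitted.
\end{lemma}
\begin{proof}
Let $\theta(I_0)$ be the average of all vertices of $\Sigma(I_0)$. We continue by induction on $k$, with the additional requirement that $\theta$ vanish on every sequence containing an isomorphism. Denote the right-hand side of \eqref{eqn04} by $z$. By induction and the simplicial identities, $z$ is a reduced $(k-1)$-cycle.

Suppose that the arrow $I_j\leftarrow I_{j+1}$ is an isomorphism. The two terms of $z$ that omit $I_j$ and $I_{j+1}$ cancel. All other terms vanish, since they still contain this arrow. Thus $z=0$, and we put $\theta(I_0,\dots,I_k)=0$.

If no arrow is an isomorphism, then $|I_0|>\dots>|I_k|\geq2$. These numbers are even, so $|I_0|/2\geq k+1$. The sphere $\Sigma(I_0)$ therefore has dimension at least $k$, and $z$ is a boundary. The finite automorphism group of the sequence fixes $z$. Choose a filling of $z$, average it over this group, and transport the result to all isomorphic sequences.
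\end{proof}

We fix such an assignment once and for all. There are only finitely many isomorphism classes of sequences of a given length with $|I_0|\leq2d$. On these the $\ell^1$-norm of $\theta$ is thus uniformly bounded.

Let $Y\subseteq X\times X$ be the subcomplex formed by the products $c\times c'$ of cubes at distance at least $\rho$.

\begin{prop}\label{prop03}
There is an equivariant chain map $g\colon C_*(P)\to C_*(X\times X)$ such that the chains $g(p_0<\dots<p_k)$ have uniformly bounded $\ell^1$-norm and are supported in $Y$ whenever $p_k$ is regular.
\end{prop}
\begin{proof}
Let $P'\subseteq P$ be the subposet of regular elements. By lemma \ref{lemma03}, a simplex lies in $P'$ as soon as its largest element does. We first define $g$ on $C_*(P')$ as a composition
\[
C_*(P')\xrightarrow{\ t\ }A_*\xrightarrow{\ f\ }C_*(X\times X).
\]

The complex $A_*$ is the chain complex of the homotopy colimit of the spheres $\Sigma(I_p)$. Explicitly, it is the direct sum of the spaces $(p_0,\dots,p_i)\otimes C_l(\Sigma(I_{p_i}))$, placed in degree $i+l$, over all simplices $p_0<\dots<p_i$ of $P'$. Its differential is
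\begin{align*}
\partial\big((p_0,\dots,p_i)\otimes z\big)={}&\sum_{j<i}(-1)^j(p_0,\dots,\widehat{p_j},\dots,p_i)\otimes z\\
&+(-1)^i(p_0,\dots,p_{i-1})\otimes\varphi_{p_{i-1}p_i}z\\
&+(-1)^i(p_0,\dots,p_i)\otimes\partial z,
\end{align*}
where the first two lines are absent for $i=0$. By lemma \ref{lemma03} this is a based complex.

Write $\theta(p_i,\dots,p_k)$ for the chain assigned to $I_{p_i}\leftarrow\dots\leftarrow I_{p_k}$, and put
\[
t(p_0,\dots,p_k)=\sum_{i=0}^k(p_0,\dots,p_i)\otimes\theta(p_i,\dots,p_k).
\]
Expand $\partial t(p_0,\dots,p_k)$ by means of \eqref{eqn04}. For each $i<k$ the term
\[
(p_0,\dots,p_i)\otimes\varphi_{p_ip_{i+1}}\theta(p_{i+1},\dots,p_k)
\]
occurs twice, with the signs $(-1)^i$ and $(-1)^{i+1}$. Each remaining term omits one $p_j$ and has sign $(-1)^j$. These terms add up to $t\partial(p_0,\dots,p_k)$. Thus $t$ is an equivariant chain map. Its values on simplices have uniformly bounded $\ell^1$-norm.

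\medskip

To define $f$, consider a basis element
\[
w=(p_0,\dots,p_i)\otimes(\varepsilon_0<\dots<\varepsilon_l)
\]
of $A_*$. Let $\Omega(w)$ be the union of the strands belonging to $\varphi_{p_0p_i}(\varepsilon_0)$. This is a set of halfspaces whose hyperplanes lie in $\HH_{p_0}$. Put
\[
L(w)=\Big(B_{p_i}\cap\bigcap_{h\in\Omega(w)}h\Big)\times\Big(B_{p_i}\cap\bigcap_{h\in\Omega(w)}\bar h\Big).
\]
We check that these complexes are carriers for lemma \ref{lemma01}.

The set $\varphi_{p_0p_i}(\varepsilon_0)$ contains no two opposite strands. By (S1), any two halfspaces in $\Omega(w)$ are therefore nested or have crossing hyperplanes. In either case they meet, and so do their complements. All their hyperplanes cut $B_{p_0}\subseteq B_{p_i}$. By the Helly property, both factors of $L(w)$ are non-empty. They are convex, so $L(w)$ is contractible. Its size is uniformly bounded. By (S2), the two factors are separated by at least $\rho$ hyperplanes, so $L(w)\subseteq Y$.

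Now let $w'$ be a face of $w$. If $p_0$ is omitted, then $\Omega(w')\supseteq\Omega(w)$. Indeed, by lemma \ref{lemma03}, each strand in $\varphi_{p_0p_i}(\varepsilon_0)$ is contained in a strand in $\varphi_{p_1p_i}(\varepsilon_0)$. If $\varepsilon_0$ is omitted, then again $\Omega(w')\supseteq\Omega(w)$. If $p_i$ is omitted, then $\Omega$ is unchanged by lemma \ref{lemma03}, while $B_{p_i}$ is replaced by its subcomplex $B_{p_{i-1}}$. The other faces have the same carrier as $w$. Thus $L(w')\subseteq L(w)$ in all cases.

Lemma \ref{lemma01} now provides $f$. For a simplex of $P'$, the chain $ft(p_0,\dots,p_k)$ has uniformly bounded norm and is supported in $Y\cap(B_{p_k}\times B_{p_k})$. Finally, we extend $ft$ to all of $C_*(P)$ by lemma \ref{lemma01}, using the carriers $B_{p_k}\times B_{p_k}$.
\end{proof}

We are now in a position to combine the three constructions.

\begin{proof}[\textsc{Proof of theorem \ref{theoC}}]
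The composition $g\lambda\colon E_*\to C_*(X\times X)$ is an equivariant chain map between free resolutions of $\rr$. Hence $u=U\circ g\circ\lambda$ is an invariant cocycle on $E_*$ representing $[U]$.

Let $\alpha=(x_0,\dots,x_n)$. Since $U$ vanishes on $Y$, a simplex $p_0<\dots<p_n$ of $\lambda(\alpha)$ can contribute to $u(\alpha)$ only if $p_n=(c,\sigma)$ is singular. We count these simplices. By corollary \ref{cor01} there are fewer than $2^{n+1}$ choices for $\sigma$. By proposition \ref{prop02} there is a uniformly bounded number of choices for $c$. At most $3^d2^{n+1}$ elements of $P$ lie below $p_n$. So the number of contributing simplices is uniformly bounded.

Each of them has a uniformly bounded coefficient in $\lambda(\alpha)$, and its image under $g$ has uniformly bounded $\ell^1$-norm. Consequently,
\[
|u(\alpha)|\leq K(d,\rho,n)\cdot\|U\|_\infty.
\]
For any vertex $x$, the function $(\gamma_0,\dots,\gamma_n)\mapsto u(\gamma_0x,\dots,\gamma_nx)$ is the required homogeneous group cocycle.
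\end{proof}

\section{From the diagonal to inflexibility}\label{sec04}

Let $M$ be a closed connected oriented aspherical manifold of dimension $n\geq1$, and put $\Gamma=\pi_1(M)$. We identify $H^n(M)$ with $H^n(\Gamma)$. We use two classical facts.

First, the diagonal $\Delta\subseteq M\times M$ has a Thom class in $H^n(M\times M,M\times M\setminus\Delta)$. On each slice $\{x\}\times(M,M\setminus\{x\})$ it restricts to the orientation class. Its pullback along the diagonal map is the Euler class $e\in H^n(M)$, and $\langle e,[M]\rangle=\chi(M)$. No smooth structure is needed for this, see \cite[Chapter VIII]{Dol80}.

Second, a bounded group cocycle gives a singular cocycle on $M$ of no larger norm, see \cite{Gro82}. So if $e$ is represented by a bounded group cocycle $u$, then evaluation on fundamental cycles yields
\begin{equation}\label{eqn05}
|\chi(M)|\leq\|u\|_\infty\cdot\|M\|.
\end{equation}

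\begin{proof}[\textsc{Proof of theorem \ref{theoA}}]
The case $n=0$ is trivial. Let $\Gamma$ act properly and cocompactly on a CAT(0) cube complex $X$. Then the number of edges at a vertex is bounded. Since $\Gamma$ is torsion-free, the action is free.

Consider the covering $W=(\widetilde M\times\widetilde M)/\Gamma$ of $M\times M$. The diagonal of $\widetilde M\times\widetilde M$ descends to a copy of $M$ in $W$, and the inclusion $M\to W$ is a homotopy equivalence. A neighbourhood of this copy maps homeomorphically onto a neighbourhood of $\Delta$. By excision, the Thom class gives a class $\omega\in H^n(W,W\setminus M)$ whose restriction to $M$ is $e$.

Choose an equivariant map $\psi\colon X\to\widetilde M$. The action on $X$ is cocompact and the action on $\widetilde M$ is proper. Hence the set
\[
\{(x,y)\in X\times X\mid\psi(x)=\psi(y)\}
\]
meets only finitely many $\Gamma$-orbits of cubes. For large $\rho$ it is therefore disjoint from the subcomplex $Y$ of section \ref{sec03}. Thus $\psi\times\psi$ induces a map of pairs
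\[
\big((X\times X)/\Gamma,\,Y/\Gamma\big)\longrightarrow(W,\,W\setminus M).
\]
Represent the pullback of $\omega$ by a relative cellular cocycle. This is an invariant cubical cocycle $U$ on $X\times X$ that vanishes on $Y$ and satisfies $[U]=e\in H^n(\Gamma)$. It is bounded, because only finitely many orbits of cubes lie outside $Y$.

By theorem \ref{theoC}, the class $e$ has a bounded representative. If $\chi(M)\neq0$, then \eqref{eqn05} gives $\|M\|>0$. Every map $f\colon N\to M$ then satisfies $|\deg f|\leq\|N\|/\|M\|$.
\end{proof}

For the uniform inequality we need to control the Thom cocycle as well.

\begin{proof}[\textsc{Proof of theorem \ref{theoB}}]
In the preceding proof take $X=\widetilde M$, $\psi=\id$ and $\rho=1$. Then $Y$ consists of the products of disjoint cubes. Since $n\leq d$, theorem \ref{theoC} and \eqref{eqn05} reduce the assertion to the following claim. After adding the coboundary of an invariant cochain vanishing on $Y$, the norm $\|U\|_\infty$ is bounded in terms of $d$.

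For a cube $c$, let $X_c$ be the union of the cubes disjoint from $c$, and put $D^*(c)=C^*(X,X_c)$. These complexes have dimension bounded in terms of $d$, and their incidence numbers are $0$ and $\pm1$. Thus only finitely many of them occur for given $d$, up to isomorphisms preserving the bases.

A cube $c'\not\subseteq c$ that meets $c$ does so in a single proper face. Then both $c'\setminus c$ and $\partial c'\setminus c$ are contractible. Attaching these sets one at a time shows that $X_c\to X\setminus c$ is a homology equivalence. By Alexander--Lefschetz duality, the cohomology $H^*(D(c))\cong H^*(X,X\setminus c)$ is $\rr$ in degree $n$ and zero otherwise.

For a $k$-cube $c$ put $U_c=U(c\times\,\cdot\,)\in D^{n-k}(c)$. The cocycle condition says that $\delta U_c$ is a signed sum of the $U_{c'}$ over the facets $c'$ of $c$. We bound the $U_c$ by induction on $k$. In each step we find a cochain $U_c'\in D^{n-k}(c)$, bounded in terms of $d$, such that $U_c-U_c'=\delta V_c$ for some $V_c\in D^{n-k-1}(c)$.

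For $k=0$, the cocycle $U_c$ represents the orientation class. Take for $U_c'$ the suitably signed indicator of one $n$-cube containing $c$. For $k\geq1$, the coboundary $\delta U_c$ is bounded in terms of $d$ by induction. Take for $U_c'$ a primitive of least norm. Then $U_c-U_c'$ is a cocycle of degree less than $n$, hence a coboundary.

Make these choices equivariantly. Define $V(c\times c')=(-1)^kV_c(c')$ if $\dim c=k$, and let $V$ vanish on all other cubes. This cochain is invariant and vanishes on $Y$. Replacing $U$ by $U-\delta V$ replaces $U_c$ by $U_c'$ for the $k$-cubes and changes nothing for cubes of smaller dimension. After the step $k=n$ the claim is proved.
\end{proof}

Let $S$ be a flag triangulation of $\s^{n-1}$ with vertex set $V$. The \emph{Davis manifold} $M(S)$ is the union of those faces of the cube $[-1,1]^V$ whose set of free coordinates is empty or a simplex of $S$. It is a closed orientable non-positively curved cubical $n$-manifold, and all its vertex links are isomorphic to $S$, see \cite{Dav08}. Counting faces gives $\chi(M(S))=2^{|V|}\kappa(S)$, where
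\[
\kappa(S)=1+\sum_{i\geq0}\Big(-\frac12\Big)^{i+1}f_i
\]
and $f_i$ is the number of $i$-simplices of $S$. This is the quantity of Charney and Davis \cite{CD95}. We obtain the answer to the case of Gromov's question considered in \cite{Mil24}.

\begin{cor}\label{cor02}
If $S$ is a flag sphere with $\kappa(S)\neq0$, then $M(S)$ has positive simplicial volume and is strongly inflexible. \qed
\end{cor}

\begin{ex}
For a flag $3$-sphere we have $f_2=2f_3$ and $f_3=f_1-f_0$. Hence $16\,\kappa(S)=f_1-5f_0+16$. So the $4$-manifold $M(S)$ has positive simplicial volume whenever $f_1\neq5f_0-16$. Counting vertices and edges suffices to certify that it is strongly inflexible.
\end{ex}

\begin{rem}
Asphericity cannot be omitted from theorem \ref{theoA}, as $\s^2$ shows. The converse of the theorem is false, since there are closed hyperbolic $3$-manifolds with cubulated fundamental group.

We do not obtain a constant in theorem \ref{theoB} that depends on the dimension alone. Nor does the argument bound the individual $\ell^2$-Betti numbers, since the cocycle $U$ must vanish far from the diagonal. For aspherical manifolds whose fundamental group is not cubulated, Gromov's question is not decided here.
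\end{rem}

\end{document}
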